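# Combinatorial constructions for optimal empire maps on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract:** Heawood proved in 1890 an upper bound on the number of colours needed for a map on a surface $S$ whose empires have at most $M$ countries each. We prove that his bound is attained for all but finitely many pairs $(S,M)$. More generally, Euler's formula is the only obstruction to realizing a large graph of very high minimum degree by such a map. In particular, the orientable and nonorientable genus of these graphs are determined. The maps are obtained from weighting and filling constructions.

## 1 Introduction

A state may consist of several separate territories, all of which must receive the same colour on a map. Let $S$ be a closed connected surface with Euler characteristic $\chi(S)$. An *$M$-pire map* on $S$ is a map whose countries are grouped into *empires* of at most $M$ countries each. Empires with a common border must be coloured differently. Denote by $\mathrm{chr}(S,M)$ the least number of colours that suffices for every $M$-pire map on $S$. Heawood's bound [8] is
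$$\mathrm{chr}(S,M)\le H(S,M)=\left\lfloor \frac{6M+1+\sqrt{(6M+1)^2-24\chi(S)}}{2}\right\rfloor .$$
For the sphere with $M=1$, this inequality is the Four Colour Theorem.

*Heawood's empire problem* asks when equality holds (see [11] and [12, Chapter 3]). The only known failure is the Klein bottle with $M=1$. Our main result is the following.

**Theorem 1.1** *There is an absolute constant $n_0$ such that $\mathrm{chr}(S,M)=H(S,M)$ whenever $H(S,M)\ge n_0$. Hence equality holds for all but finitely many pairs $(S,M)$.*

An *$M$-splitting* of a graph $G$ is obtained by replacing each vertex $x$ by at most $M$ vertices labelled $x$, and each edge $xy$ by one edge between a vertex labelled $x$ and a vertex labelled $y$. We derive Theorem 1.1 from a more general statement.

**Theorem 1.2** *There are absolute constants $\alpha>0$ and $n_0$ with the following property. Let $G$ be a graph on $n\ge n_0$ vertices with minimum degree at least $(1-\alpha)n$. For every $M\ge1$ and every surface $S$, some $M$-splitting of $G$ embeds in $S$ if and only if*
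$$e(G)\le 3(Mn-\chi(S)).\tag{1}$$

**Corollary 1.3** *Every such $G$ has orientable genus $\lceil (e(G)-3n+6)/6\rceil$ and nonorientable genus $\lceil (e(G)-3n+6)/3\rceil$. In particular, $G$ triangulates a surface if $3\mid e(G)$.*

The corollary is the case $M=1$. It answers, for large $n$, a question on triangular embeddings of dense graphs from [14, Chapter 4].

### 1.1 Literature review

Table I lists the cases of the empire problem that we know to have been settled. As far as we know, there was no $M\ge2$ for which Heawood's bound had been shown to be attained on all surfaces of large genus.

**Table I. Known cases of $\mathrm{chr}(S,M)=H(S,M)$**

| Surface | Conditions | Reference |
|---|---|---|
| any, except the Klein bottle | $M=1$ | Ringel and Youngs, see [16] |
| sphere | $M\ge2$ | [8, 10] |
| projective plane | all $M$ | [9] |
| torus | all $M$ | Taylor, see [11] |
| Klein bottle | $M\ge2$ | [2, 11] |
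| other surfaces | $H(S,M)$ in certain classes modulo 12 | [11] |

Our design terminology and the semi-cyclic form of our blocks come from the work of Feng and Chang [6] on optical orthogonal codes. They inflate the blocks of a master design by semi-cyclic $H$ designs, fill in the holes that remain, and establish optimality by counting the leave. Here a triangle is inflated to a semi-cyclic design carried by a surface, the holes are faces, and the leave is counted by Euler's formula.

Several other ideas are borrowed.

- The triangular embedding of $K_{w,w,w}$ is classical [20], and the spheres of Construction 3.4 follow the thickness construction of Beineke and Harary [1].
- Triangle packings were used to estimate the genus of random graphs by Rödl and Thomas [18].
- Section 5 uses the absorbing method [17] with Montgomery's templates [15].
- The order in which we reserve, pack and cover edges is that of [3, 13].

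### 1.2 Outline of the paper

Section 2 describes the problem by labelled maps. Section 3 gives the weighting constructions, and Section 4 gives the filling construction. In Section 5 we build faces whose diagonals can take up any leave of the right size inside a fixed sparse graph. Theorem 1.2 is proved in Section 6, and Section 7 concludes. Two routine proofs are placed in the Appendices.

Throughout, $O(\cdot)$ hides absolute constants, and $a\ll b$ means that $a$ is sufficiently small in terms of $b$.

## 2 Combinatorial descriptions

### 2.1 Splittings and Heawood's bound

An $M$-splitting of $G$ is a simple graph with $e(G)$ edges and at most $Mn$ vertices. So (1) is necessary by Euler's formula.

**Proof of Theorem 1.1 from Theorem 1.2.** For $G=K_n$, condition (1) reads $n^2-(6M+1)n+6\chi(S)\le0$. The roots of this quadratic differ by at least 1, so $n=H(S,M)$ satisfies it. Embed an $M$-splitting of $K_n$ in $S$ and enlarge its vertices to countries. This gives an $M$-pire map with $n$ pairwise adjacent empires. Finally, $H(S,M)<n_0$ bounds both $M$ and $-\chi(S)$. $\Box$

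### 2.2 Labelled maps

From now on the vertices of $G$ are called *labels*. A *labelled map* is a graph cellularly embedded in a closed, possibly disconnected surface, with a label on each vertex, such that:

- the labels at the ends of each edge form an edge of $G$, and no edge of $G$ arises twice;
- each face is bounded by a cycle with 3, 4 or 5 distinct labels.

The edges of $G$ that arise are called *used*. A *triangle* always means a triangular face. A label lies on fewer than $n$ triangles, and a pair of labels lies on at most two.

Suppose the map has $V$ vertices, $E$ edges and total Euler characteristic $\chi$. Let $D$ be the sum of $\ell-3$ over all faces, where $\ell$ is the length of the face. Euler's formula gives
$$E+D=3(V-\chi).\tag{2}$$

**Construction 2.1** *Each of the following operations turns a labelled map into a labelled map, provided that its new edges correspond to unused edges of $G$.*

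1. *Claw.* Put a new vertex inside a triangle and join it to the three corners.
2. *Tube.* Take triangles $T,T'$ with disjoint labels. Remove their interiors and join their boundaries by the side of an antiprism, a cylinder with six triangles and six new edges. Then $\chi$ drops by 2. Each vertex of $T$ lies on a new triangle with two vertices of $T'$, and conversely.
3. *Fusion.* Take triangles $uab$ and $u'cd$, where $u\ne u'$ have the same label and $a,b,c,d$ have distinct labels. Join them by an antiprism containing the edge $uu'$. After renaming, its new edges are $uu',u'a,ad,db,bc,cu$. Contract $uu'$, and delete $u'a$ and $cu$, which are now parallel to old edges. Then $u$ and $u'$ become one vertex, $\chi$ drops by 2, and the three remaining new edges lie between $\{a,b\}$ and $\{c,d\}$.

An antiprism can be attached with either orientation of the second triangle, even if one of its edges is prescribed. When all components are oriented, we always attach it so as to respect their orientations.

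## 3 Weighting constructions

Let $w$ be a large power of 3. Give weight $w$ to the points of a triple. The result is a copy of $K_{w,w,w}$, which we call a *block*. Denote its vertices by $a_i,b_i,c_i$, $i\in Z_w$.

We quote the following theorem of Glock, Kühn, Lo, Montgomery and Osthus [7]. Its constant rests on results of Yuster [21] and Dross [5], and it is important that this constant does not depend on $F$.

**Theorem 3.1** ([7]) *Let $F$ be a 3-chromatic graph and let $n$ be sufficiently large in terms of $F$. Let $G'$ be a graph on $n$ vertices with minimum degree at least $0.95n$. If $e(F)\mid e(G')$ and the greatest common divisor of the degrees of $F$ divides every degree of $G'$, then $G'$ decomposes into copies of $F$.*

**Lemma 3.2** *Fix $w$ and $\varepsilon>0$, and let $n$ be large. Every graph on $n$ vertices with minimum degree at least $0.96n$ has a packing by edge-disjoint blocks whose leave has maximum degree at most $\varepsilon n$.*

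The proof is in Appendix I. A block can be put on a surface in two ways.

**Construction 3.3** (Weighting Construction I) *A block triangulates an orientable surface. Each vertex can be given two triangles containing it, called its* own *triangles, so that these $6w$ triangles are distinct and each vertex lies on exactly six of them.*

**Proof** Call $\{a_i,b_j,c_k\}$ *white* if $i+j=2k$, and *black* if $i+j=2k+1$. Since $w$ is odd, each edge lies in one white and one black triple. Both families are invariant under adding 1 to all subscripts. In the language of [6], each is a semi-cyclic $H(3,w,3,2)$.

Around $a_i$, crossing a white triple and then a black one leads from $b_j$ to $b_{j+1}$. So the triples at $a_i$ form a single cycle of length $2w$. The same calculation applies around $b_j$ and $c_k$, and hence the triples form a surface. Orient white triples as $(a,b,c)$ and black triples as $(a,c,b)$.

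Each $Z_w$-orbit of triangles partitions the vertices. Take six white orbits, and assign two of them to each of the three classes of vertices. $\Box$

**Construction 3.4** (Weighting Construction II) *A block contains $w/3$ edge-disjoint spanning triangulations of the sphere, which together miss at most four edges at each vertex. One triangle of each sphere, called its* plug, *can be chosen so that the plugs are vertex-disjoint.*

**Proof** For $0\le j<w/3$ and $i\in Z_w$, let $T_{j,i}=\{a_i,b_{i+3j},c_{i+6j}\}$. Join $T_{j,i}$ to $T_{j,i+1}$ by the antiprism whose six edges join vertices with different letters.

For fixed $j$, the triples and antiprisms use the differences $3j+\{-1,0,1\}$ from $a$ to $b$ and from $b$ to $c$. They use the differences $6j+\{-1,0,1\}$ from $a$ to $c$. As $j$ varies, every edge of the block is used exactly once.

For each $j$, omit the antiprism between $T_{j,j}$ and $T_{j,j+1}$, and close the resulting cylinder with these two triangles. Take $T_{j,j}=\{a_j,b_{4j},c_{7j}\}$ as the plug. Since 4 and 7 are units modulo $w$, the plugs are disjoint, and so are the triangles $T_{j,j+1}$. Thus each vertex lies in at most two omitted antiprisms. $\Box$

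We call these the realizations of *type I* and *type II*. Type I spends the edges of a block on genus, and type II spends them on new countries.

## 4 Filling constructions

Consider a labelled map, a graph $\Gamma$ of unused edges of $G$, and a set $\mathcal S$ of triangles, called the *stock*. The pair $(\Gamma,\mathcal S)$ is *$\eta$-rich* if:

- each label lies on at least $\eta n$ stock triangles;
- for every set $U$ of at most six labels, at least $\eta n^2$ stock triangles have all their labels in the common $\Gamma$-neighbourhood of $U$.

**Lemma 4.1** *Let $1/n\ll\rho,s\ll1$. Suppose that each label lies on between $sn/4$ and $2sn$ stock triangles, and that $\Gamma$ has minimum degree at least $(1-20s)n$. Then $(\Gamma,\mathcal S)$ is $(s/20)$-rich. If $R$ contains each edge of $\Gamma$ independently with probability $\rho$, then $(R,\mathcal S)$ is $(\rho^{18}s/40)$-rich with probability $1-o(1)$.*

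**Proof** There are at least $sn^2/12$ stock triangles. At most $120sn$ labels lie outside the common neighbourhood of $U$, and they lie on at most $240s^2n^2\le sn^2/30$ stock triangles. This proves the first assertion.

Each remaining triangle lies in the common $R$-neighbourhood of $U$ with probability at least $\rho^{18}$. The events that different labels belong to this neighbourhood are independent, and each affects the count by at most $n$. Apply McDiarmid's inequality and a union bound over $U$. $\Box$

We now modify the map by a sequence of *jobs*. A stock triangle *fits* $U$ if it is still a face and each of its labels is joined to each label of $U$ by a still unused edge of $\Gamma$.

- **Attach$(P)$**, for a given triangle $P$. Select a stock triangle fitting the labels of $P$, and join the two by a tube.
- **Handle.** Select a stock triangle $T$ and perform Attach$(T)$.
- **Copy$(x)$.** Select a stock triangle fitting $\{x\}$, and insert a claw with label $x$.
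- **Merge$(u,P;u',P')$**, for vertices $u\ne u'$ with the same label on given triangles $P,P'$. Select $T_1$ fitting the labels of $P\cup P'$, and join $P'$ to $T_1$ by a tube. Then select $T_2$ fitting the labels of $P\cup T_1$, and join $P$ to $T_2$ by a tube. Now $u'$ lies on a triangle with two vertices of $T_1$, and $u$ lies on one with two vertices of $T_2$. The pairs between $T_1$ and $T_2$ are still unused, so we can fuse $u$ with $u'$.
- **Merge$(u,P)$**, for a vertex $u$ on no stock triangle. Select a stock triangle $P'$ with a vertex $u'$ having the label of $u$, and perform Merge$(u,P;u',P')$.
- **Cover$(xy)$**, for an unused edge $xy$ of $G$ outside $\Gamma$. Select a stock triangle $abc$ fitting $\{x,y\}$. Insert a claw $u$ with label $x$ in $abc$, and then a claw $v$ with label $y$ in $uab$. The edge $xy$ is now used.
- **Cover$^*(xy)$.** Perform Cover$(xy)$, Merge$(u,ubc)$ and Merge$(v,vab)$.

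A job selects at most seven stock triangles and uses at most 35 edges of $\Gamma$.

In a list of jobs, the given triangles must be distinct and outside the stock, the given edges must be distinct, and the given pairs $u,u'$ must form a forest. The last condition ensures that no vertex is merged with itself. A list is *$\theta$-bounded* if it has at most $\theta n^2$ jobs and each label occurs in the given data of at most $\theta n$ jobs.

**Construction 4.2** (Filling Construction) *Let $1/n\ll\theta\ll\eta$, and let $(\Gamma,\mathcal S)$ be $\eta$-rich. Then every $\theta$-bounded list can be carried out using $O(\sqrt\theta\,n)$ new edges at each label. Of the original faces, only the given and the selected triangles are destroyed. The unused parts of $\Gamma$ and $\mathcal S$ form an $(\eta/2)$-rich pair.*

**Proof** Call a label *heavy* once it has occurred on $\sqrt\theta\,n$ selected triangles. There are never more than $21\sqrt\theta\,n$ heavy labels. We select only triangles without heavy labels, except that in Merge$(u,P)$ the label of $u$ on $P'$ may be heavy.

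As long as this is possible, each label takes part in $O(\sqrt\theta\,n)$ jobs. So it loses $O(\sqrt\theta\,n)$ edges of $\Gamma$ and $O(\sqrt\theta\,n)$ stock triangles.

Suppose that we need a triangle fitting $U$. There were originally $\eta n^2$ candidates, and at most $7\theta n^2$ have been destroyed. Only $O(\sqrt\theta\,n)$ labels are heavy or are joined to $U$ by a used edge of $\Gamma$, and each lies on fewer than $n$ triangles. So at least $\eta n^2/2$ candidates remain.

Suppose that we need a stock triangle with a given label. Of the original $\eta n$ candidates, $O(\sqrt\theta\,n)$ have been destroyed, and each other heavy label excludes at most two. So at least $\eta n/2$ remain. The same counts prove the last assertion. $\Box$

## 5 Auxiliary designs

### 5.1 Switches

A *switch* is a cycle of length 4 or 5 in $G$ all of whose chords are edges of $G$. To *set* a switch is to choose one chord of a 4-cycle, or two noncrossing chords of a 5-cycle. If the switch bounds a face, the chosen chords triangulate that face.

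A *segment* for a set switch is a sequence $y_1,\ldots,y_7$ of distinct labels such that either

- the switch is $y_3y_4y_7y_6$ and its chosen chord is $y_4y_6$, or
- the switch is $y_1y_3y_6y_7y_4$ and its chosen chords are $y_4y_3$ and $y_4y_6$.

The *edges of the segment* are the pairs $y_iy_j$ with $0<|i-j|\le3$. They include the sides and the chosen chords of the switch, but not its other chords.

**Lemma 5.1** (Montgomery [15, Lemma 10.7]) *For every sufficiently large $r$ there is a bipartite graph of maximum degree at most 40 with classes $X$ and $Y\cup Z$, where $|X|=3r$ and $|Y|=|Z|=2r$, such that $X$ has a perfect matching onto $Y\cup Z'$ for every $r$-subset $Z'$ of $Z$.*

**Construction 5.2** *Let $1/n\ll\rho\ll s\ll1$. Let $G_1$ be a spanning subgraph of $G$ with minimum degree at least $(1-20s)n$. Let $R\subseteq G_1$ have at least $n$ edges and maximum degree at most $2\rho n$, and let $R_0\subseteq R$ have $m$ edges. Then there is a family of switches in $G_1$ with the following properties, where $A$ is the union of $R$ and the set of all their chords.*

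1. *For every $m$-subset $R'$ of $R$, the switches can be set so that the chosen chords are exactly the edges of $A\setminus R'$, each chosen once.*
2. *For one such setting with $R'=R_0$, the switches have segments whose edge sets are pairwise disjoint, lie in $G_1$, and meet $A$ only in their chosen chords. Each label lies in $O(\sqrt\rho\,n)$ segments.*

**Proof** We first build the switches abstractly from $R$ and *new* vertices, and then label the new vertices. A *new edge* has two new vertices as its ends.

*Step 1 (links).* For vertex-disjoint edges $e,f$, take a new edge $g$. Take one 4-cycle with chords $e,g$ and another with chords $g,f$. This *link* can be set to choose $g$ together with either one of $e,f$.

*Step 2 (forks).* Let $e_1,e_2,e_3$ be edges, not necessarily distinct. Take a 5-cycle on new vertices, and number its chords $d_1,\ldots,d_5$ so that consecutive chords do not cross. Then $d_2$ and $d_4$ are vertex-disjoint. Add links for the pairs
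$$(d_2,d_4),\quad(d_1,e_1),\quad(d_3,e_2),\quad(d_5,e_3).$$
Set the 5-cycle to $\{d_1,d_2\}$, $\{d_2,d_3\}$ or $\{d_4,d_5\}$, and let the links choose the remaining chords $d_i$. The one link that is left free chooses $e_1$, $e_2$ or $e_3$ respectively. So this *fork* can choose each of its internal chords once, together with any one of $e_1,e_2,e_3$.

*Step 3 (selectors).* For a list $e_1,\ldots,e_{40}$, take new edges $f_1,\ldots,f_{37}$ and forks for
$$(e_1,e_2,f_1),\ (f_1,e_3,f_2),\ \ldots,\ (f_{37},e_{39},e_{40}).$$
Given $i$, let the fork of $e_i$ choose $e_i$. Let earlier forks choose their last entry and later forks their first entry. So this *selector* can choose each internal chord once, together with any one edge of its list.

*Step 4 (template).* Apply Lemma 5.1 with $r=|R|$. Identify $r$ vertices of $Z$ with the edges of $R$. Identify $m$ further vertices of $Z$, and all vertices of $Y$, with disjoint new edges. Delete the other $r-m$ vertices of $Z$.

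After removing any $m$ edges of $R$, exactly $r$ vertices of $Z$ remain, so the required perfect matching exists. For each vertex of $X$, take a selector for its neighbours, with repetitions to bring the list to length 40. The perfect matchings give property 1.

Fix a setting for $R_0$, and extend each switch to a segment by two or three new vertices. Every side belongs to just one switch and is not a chord of any switch. Hence the edge sets of the segments are disjoint and meet $A$ only in chosen chords.

*Step 5 (labelling).* Let $W$ consist of $R$ and all pairs lying in a common segment. It has $O(\rho n^2)$ new vertices, each of degree $O(1)$. Its old vertices have degree $O(\rho n)$, and the only edges between old vertices are those of $R$.

Regard each old vertex as its own label. Label the new vertices one at a time, giving a vertex $z$ a label which

- has been given to fewer than $\sqrt\rho\,n$ new vertices;
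- differs from the labels of all labelled vertices that share a new neighbour with $z$;
- is joined to the label of each labelled neighbour of $z$ by an edge of $G_1\setminus R$ not taken before.

The second rule ensures that the labelled neighbours of a new vertex have distinct labels. At all times $O(\sqrt\rho\,n)$ edges have been taken at each label. The three rules therefore exclude only $O(sn)$ labels, and the process succeeds. It maps the edges of $W$ injectively into $G_1$, which gives property 2. $\Box$

### 5.2 Layers

Start from a triangle $v_{-2}v_{-1}v_0$ of a labelled map. Insert $v_1,v_2,\ldots$ in turn, each as a claw in the triangle formed by its three predecessors. The surface does not change.

Two vertices of this sequence are adjacent when their indices differ by at most 3, so all but the first three and last three have degree 6. The triangles
$$v_iv_{i+1}v_{i+3}\quad\text{and}\quad v_iv_{i+2}v_{i+3}$$
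are not destroyed by later insertions.

Suppose that the labels of seven consecutive vertices form a segment. Then the triangles with labels $y_4y_6y_7$, $y_3y_4y_6$ and $y_1y_3y_4$ are faces. So deleting the chosen chords leaves a face bounded by the switch.

A *layer* consists of $n$ consecutive vertices of the sequence that carry all $n$ labels.

**Lemma 5.3** *Let $n$ be large. Let $J$ be a graph on the labels, of maximum degree at most $n/100$, containing all non-edges of $G$ and all used edges. Suppose that at most $n/30$ label-disjoint segments are given, whose edges are unused edges of $G$ lying in $J$. Then the sequence can be extended by a layer whose first half contains these segments, and whose other new edges all lie outside $J$.*

The proof is in Appendix II.

## 6 Optimal empire maps

We now prove the sufficiency of (1) in Theorem 1.2. Choose constants
$$1/n\ll\alpha\ll1/w\ll\varepsilon\ll\mu\ll\rho\ll s\ll1,$$
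where $w$ is a power of 3. None of them depends on $S$ or $M$.

**Step 0 (normalization).** Let $t(x)$ be the intended number of vertices with label $x$, initially $M$. Put
$$\sigma=3\Big(\sum_x t(x)-\chi(S)\Big)-e(G)\ge0 .$$
While $\sigma\ge3$ and some $t(x)>1$, decrease a largest $t(x)$ by 1.

If all $t(x)$ reach 1, then $\chi(S)\le n-e(G)/3$ is very negative. In that case, while $\sigma\ge6$, remove a handle from $S$, keeping its orientability type. An embedding in the new surface gives one in the old surface.

So we may assume that $0\le\sigma\le5$ and that $t(x)\in\{M_0,M_0+1\}$ for all $x$, for some $M_0\ge1$. We distinguish
$$\text{Case A: } M_0\le sn,\qquad\qquad\text{Case B: } M_0>sn.$$

Let $S_0$ be the sphere if $S$ is orientable, the projective plane if $\chi(S)$ is odd, and the Klein bottle otherwise. Then $\chi(S_0)-\chi(S)$ is even and nonnegative. Begin with a triangulation of $S_0$ on at most nine vertices, labelled by distinct vertices of a clique of $G$. All layers will be inserted in one of its triangles, forming a single sequence. This component is the *main piece*.

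Every other component that we add will be orientable. Hence the map is always orientable exactly when $S$ is, and $\chi\equiv\chi(S)\pmod 2$.

**Step 1 (the stock).** In Case A, apply Lemma 3.2 to the unused edges, and keep each block independently with probability $s$. By Chernoff's bound we may assume that each label lies in $(1\pm0.1)sn/(2w)$ kept blocks. Add these blocks to the map as components of type I. Let $\mathcal S_1$ consist of their black triangles. Let $\mathcal S$ consist of their white triangles other than the own triangles.

In Case B, add $N_0=\lceil sn/3\rceil$ layers without segments, by Lemma 5.3. Let $\mathcal S$ consist of the triangles $v_iv_{i+2}v_{i+3}$ within these layers.

In both cases, each label lies on between $sn/4$ and $2sn$ triangles of each stock. The graph $G_1$ of unused edges has minimum degree at least $(1-4s)n$.

**Step 2 (the reserve).** Put each edge of $G_1$ into $R$ with probability $\rho$. Then put each edge of $R$ into $R_0$ with probability $\mu/\rho$. All choices are independent. By Lemma 4.1 and Chernoff's bound, we can fix an outcome such that:

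- $(R,\mathcal S)$ is $\eta$-rich, where $\eta=\rho^{18}s/40$;
- $R$ has maximum degree at most $2\rho n$;
- $m=|R_0|$ satisfies $\mu n^2/4\le m\le\mu n^2$;
- in Case B, all degrees of $R_0$ are $\mu(n-6N_0)\pm\varepsilon n$.

**Step 3 (the switches).** Apply Construction 5.2. Each label lies in at most $k=O(\sqrt\rho\,n)$ segments.

Distribute the segments greedily into $N_1=40k$ groups, each consisting of at most $n/30$ label-disjoint segments. This is possible because a segment meets at most $7k$ groups, and at most $30k$ groups are full.

Add one layer for each group by Lemma 5.3. Here $J$ consists of the non-edges of $G$, the used edges, $A$, and the edges of all segments. In Case A, add $M_0-1$ further layers without segments in the same way. The maximum degree of $J$ never exceeds $12sn$.

Now delete the chosen chords of all switches. Each switch then bounds a face, and all other faces are triangles. No edge of $A$ is used, and
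$$D=|A|-m.\tag{3}$$
The faces bounded by switches will not be touched until Step 7.

**Step 4 (Case A only: removing surplus vertices).** For each label, list its vertices in the blocks of Step 1. Prescribe a Merge for each two consecutive vertices of the list, using their own triangles.

Every vertex of the main piece lies on at least three triangles. Indeed, a vertex on a switch had degree 6, and its switch took at most three of its triangles. By Hall's theorem, we can assign distinct triangles $P_u\ni u$ to all vertices $u$ of the main piece. Prescribe Merge$(u,P_u)$ for each such $u$ outside the last $M_0-1$ layers.

This list is $O(\sqrt\rho)$-bounded. Let $\Gamma$ consist of the unused edges outside $A$. By Lemma 4.1, $(\Gamma,\mathcal S_1)$ is $(s/20)$-rich. So Construction 4.2 carries out the list, using $O(\rho^{1/4}n)$ edges at each label and leaving $R$ and $\mathcal S$ untouched.

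The map is now connected, and each label occurs on exactly $M_0$ vertices. In Case B the map was connected already.

**Step 5 (weighting and filling).** Let $G'$ consist of the unused edges outside $A$. Its minimum degree is at least $(1-20s)n$. Pack $G'$ with blocks by Lemma 3.2. In Case A, give every block type I.

In Case B, put $N=N_0+N_1$, so that $N\le sn/2$. Before the chords were deleted in Step 3, each label met $6N+O(1)$ used edges, and the unused part of $A$ was exactly $R_0$. Hence all degrees of $G'$ are $d\pm2\varepsilon n$, where
$$d=n-6N-\mu(n-6N_0).$$
So each label lies in $(d\pm3\varepsilon n)/(2w)$ blocks. Put
$$p=\min\Big\{1,\ \frac{6(M_0-N-4\varepsilon n)}{d}\Big\}>0 .$$
Give each block type II with probability $p$, and type I otherwise, independently. A block of type II has $w/3$ vertices for each of its labels. By Chernoff's bound we may assume that, for every label, the blocks of type II supply $pd/6\pm\varepsilon n$ vertices.

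In both cases, add the realized blocks to the map as new components. Let $L$ consist of the edges outside $A$ that are still unused. Its maximum degree is at most $\varepsilon n+2n/w\le2\varepsilon n$. Prescribe the following jobs:

- Merge$(u,P)$ for every vertex $u$ of a new block of type I, where $P$ is one of its own triangles;
- Attach$(P)$ for the plug $P$ of every sphere of type II;
- for every $xy\in L$, Cover$^*(xy)$ in Case A and Cover$(xy)$ in Case B.

Each label lies in at most $n/(2w)$ blocks, so this list is $3\varepsilon$-bounded. Carry it out by Construction 4.2 with the pair $(R,\mathcal S)$.

The map is again connected, and every edge of $G$ outside $A$ is used. The used edges of $A$ lie in $R$, and their number $h$ is at most $105\varepsilon n^2\le m/2$.

**Step 6 (counting the leave).** Let $c(x)$ be the present number of vertices with label $x$. In Case A we have $c(x)=M_0$. In Case B, the vertices of the type I blocks have been merged away, and the Cover jobs add at most $2\varepsilon n$ vertices for each label. Therefore
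$$c(x)=N+pd/6\pm4\varepsilon n .$$
By the choice of $p$, the deficits $t(x)-c(x)$ have the following properties in both cases.

- They are nonnegative, and any two differ by at most $9\varepsilon n$.
- They are all at most $9\varepsilon n$, unless we are in Case B with $p=1$.

The map has $E=e(G)-|A|+h$ edges. By (2) and (3),
$$e(G)-m+h=3\Big(\sum_x c(x)-\chi\Big).$$
Comparing this with the definition of $\sigma$ gives
$$3\sum_x\big(t(x)-c(x)\big)+3\big(\chi-\chi(S)\big)=m+\sigma-h.\tag{4}$$
The right side lies between $m/2$ and $m+5$.

We claim that $\chi\ge\chi(S)$. In Case B with $p=1$, we have only inserted claws and attached spheres, so $\chi=\chi(S_0)\ge\chi(S)$. Otherwise the first term of (4) is at most $27\varepsilon n^2<m/2$, and the claim follows from (4).

Both terms on the left of (4) are therefore nonnegative. It follows that $\chi-\chi(S)\le\mu n^2$ and that the deficits sum to at most $\mu n^2$. Since any two deficits differ by at most $9\varepsilon n$, each is at most $2\mu n$.

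**Step 7 (final).** Prescribe $t(x)-c(x)$ jobs Copy$(x)$ for each label $x$, and $(\chi-\chi(S))/2$ jobs Handle. This list is $O(\mu)$-bounded. The remaining part of $(R,\mathcal S)$ is $(\eta/2)$-rich, so Construction 4.2 applies.

The resulting surface is connected and has the orientability type and Euler characteristic of $S$. Hence it is $S$. Each label $x$ occurs on exactly $t(x)\le M$ vertices.

The derivation of (4) applies to this map as well, and the left side is now zero. So exactly $m+\sigma\ge m$ edges of $R$ are used. Let $R'$ consist of $m$ of them. By Construction 5.2, the switches can be set so that their chosen chords are the edges of $A\setminus R'$. Draw these chords inside their faces.

Every edge of $G$ is now represented. After deleting the $\sigma$ repeated edges, we have an $M$-splitting of $G$ embedded in $S$. This proves Theorem 1.2. $\Box$

## 7 Conclusion

We have shown that Heawood's bound for empire maps is attained outside a finite set of pairs $(S,M)$. The constructions treat orientable and nonorientable surfaces together, and they need no division into residue classes.

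The pairs with $H(S,M)<n_0$ that are not in Table I remain open. We have not computed $n_0$, and the value given by the proof would be far beyond a computer search. Deciding whether the Klein bottle with $M=1$ is the only exception will require direct constructions.

Another question is the best value of $\alpha$ in Corollary 1.3. A triangulation gives a fractional triangle decomposition of $G$. In view of the recent proof of Nash-Williams' conjecture [4], it is natural to ask whether minimum degree $(3/4+o(1))n$ is enough.

## Appendix I

**Proof of Lemma 3.2.** Delete fewer than $3w^2$ edges so that the number of edges is divisible by $3w^2$. Number the vertices $x_1,\ldots,x_n$. For $i=1,\ldots,n-1$ in turn, let $q\in\{0,\ldots,2w-1\}$ be the current degree of $x_i$ modulo $2w$, and proceed as follows.

Find a copy of $K_{w-1,w,w}$ in the current common neighbourhood of $x_i$ and $x_{i+1}$, avoiding all vertices that belong to at least $\sqrt n$ earlier copies. Delete its edges. Consider the $2w$ vertices in its two larger classes. Delete the edges from $x_i$ to $q$ of them, and from $x_{i+1}$ to the other $2w-q$.

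This step deletes exactly $3w^2$ edges, and each vertex of the copy loses exactly $2w$. Afterwards the degrees of $x_1,\ldots,x_i$ are divisible by $2w$.

Throughout the process each vertex loses $O(w^2\sqrt n)$ edges, and at most $3w\sqrt n$ vertices must be avoided. So we search in a set of at least $0.89n$ vertices, each of which has at most $0.05n$ non-neighbours. The required copy exists by the Erdős–Stone theorem.

At the end the degree sum is divisible by $2w$, so the degree of $x_n$ is too. Apply Theorem 3.1 with $F=K_{w,w,w}$. The deleted edges form the leave. $\Box$

## Appendix II

**Proof of Lemma 5.3.** Choose the first three labels of the layer greedily. They should avoid the given segments and the three preceding labels, and the nine edges they create should lie outside $J$. Add these nine edges to $J$, and let $\Delta\le n/100+9$ be its new maximum degree.

Put the $j$th segment in positions $10j+1,\ldots,10j+7$. Call the positions not yet filled *free*. There are at least $n/2$ of them.

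Call two positions of the layer *close* if they are at distance at most 3. Every close pair contains a free position, unless it lies within a segment or within the first three positions. A close pair is *bad* if it contains a free position and its labels form an edge of $J$. Assign the remaining labels to the free positions so that the number of bad pairs is least.

Suppose that a bad pair contains the free position $i$, with label $x$. We use the exchange argument of Sauer and Spencer [19]. At most $6\Delta$ positions carry a label that is $J$-adjacent to the label of a position close to $i$. At most $6\Delta$ positions are close to a position whose label is $J$-adjacent to $x$.

Since $12\Delta+7<n/2$, some free position $j$ with $|i-j|>3$ is of neither kind. Exchange the labels at $i$ and $j$. No pair containing $i$ or $j$ is now bad, and all other pairs are unchanged. This contradicts minimality.

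So there are no bad pairs. The edges within the layer are distinct because its labels are distinct. They differ from the edges joining the layer to earlier vertices, because those edges were chosen outside the segments and then put into $J$. $\Box$
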